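# Skew-shift Schrödinger operators at large coupling have no spectral gaps

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$ and $\|x\|=\operatorname{dist}(x,\mathbb Z)$. Let $f:\mathbb T\to\mathbb R$ be real-analytic and nonconstant. For a sequence of phases $\theta=(\theta_n)$, consider on $\ell^2(\mathbb Z)$ the operator
$$(H_\theta\psi)(n)=h\big(\psi(n+1)+\psi(n-1)\big)+f(\theta_n)\psi(n).$$
For the skew-shift phases $\theta_n=\alpha n^2$, the spectrum is conjectured to be an interval [B, Ch. 15].

**Previous results.** The best result I know for this model is Krüger's [K]. If $\|q\alpha\|\ge cq^{-2}$ for all $q\ge1$ and $h<h_0(f,c,\delta)$, then the spectrum contains
$$\mathcal E_\delta=\{f(y):|f'(y)|\ge\delta\}.$$
His proof uses the large deviation estimates of Bourgain, Goldstein and Schlag [BGS]. It omits neighbourhoods of both spectral edges, even for the cosine.

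Later, Goldstein, Schlag and Voda [GSV] proved that the spectrum is an interval at large coupling for Diophantine *translations* of $\mathbb T^d$, $d\ge2$, and generic trigonometric polynomials. Their theorem does not cover skew-shifts. In the opposite direction, generic continuous functions on $\mathbb T^2$ give Cantor spectrum over the skew-shift [ABD].

I know of no result that excludes all gaps for $f(\alpha n^2)$, or that gives an interval without an arithmetic condition on $\alpha$. This account of the literature is from memory.

**Theorem A.** *There is $h_0>0$, depending only on $f$, such that the following hold for $0<h<h_0$.*

1. *For every real sequence $\theta$ and every $E\in[\min f,\max f]$, there are $x,y\in\mathbb R$ such that the operator with phases $\theta_n+nx+y$ has an exponentially decaying eigenfunction with eigenvalue $E$.*
2. *For every real polynomial $p$ of degree at least $2$ with irrational leading coefficient, $[\min f,\max f]\subset\sigma(H_p)$.*

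**Theorem B.** *Suppose $f$ attains its maximum and its minimum at one point each, and $f''\ne0$ at both. Let $d\ge2$. Suppose $\|q\alpha\|\ge cq^{-\nu}$ for all $q\ge1$, for some $c>0$ and $\nu\ge1$. Then for $0<h<h_0(f,\alpha,d)$ and every real polynomial $p(n)=\alpha n^d+\cdots$ of degree $d$,*
$$\sigma(H_p)=[E_-,E_+],$$
*where*
$$E_+=\max f+2h\cos\tfrac{\pi}{d+1}+O(h^2),\qquad E_-=\min f-2h\cos\tfrac{\pi}{d+1}+O(h^2).$$
*Every $E\in[E_-,E_+]$ is an eigenvalue, with exponentially decaying eigenfunction, for some such $p$.*

Theorem A contains Krüger's main theorems. It removes the Diophantine condition, replaces $\mathcal E_\delta$ by the whole range of $f$, and is uniform in $\alpha$ and in the degree.

Theorem B proves the no-gap conjecture at large coupling for the cosine and for an open dense set of $f$, in every degree.

I prove nothing for large $h$. For Liouville $\alpha$, or for degenerate or repeated global extrema, gaps remain possible within $2h$ of the spectral edges.

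**Method and credit.** Following an eigenvalue curve with $x$ as a fast variable is Krüger's idea, building on work of Bourgain and Goldstein. Complexifying phases to bound determinants from below goes back to Herman and to Sorets–Spencer. Identity (P3) below plays the role of the Goldstein–Schlag avalanche principle. Treating the edges separately by convexity follows [GSV].

There are two new ingredients. The first is a potential-theoretic induction in complex $x$, which replaces large deviation estimates. The second is a determinant inequality at the edge (Lemma 6). No result of [K] is used.

**The hull.** Fix $d\ge2$ and an irrational $\alpha$, and put $\beta=d!\,\alpha$. Let $\Theta$ be the set of $\mathbb T$-valued sequences whose $d$-th difference is $\beta$. These are the reductions of the polynomials $\alpha n^d+\cdots$, and each is determined by $d$ consecutive values.

The shift on $\Theta\cong\mathbb T^d$ is the skew-shift. It is minimal, and Haar measure is its only invariant probability measure [F]. By minimality and strong convergence, $\sigma(H_\theta)$ is the same for all $\theta\in\Theta$. Since $\Theta$ is invariant under adding $nx+y$, part 1 of Theorem A implies part 2.

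## 2. Two tools

### Determinants

Multiply $f$ and $h$ by a common constant. We may then assume that $f$ is holomorphic near a strip $|\operatorname{Im}z|\le\rho\le1$, with $|f|,|f'|\le1/8$ there. We take $|E|\le1/4$ and $h\le1/16$.

For phases in this strip, put $v_n=E-f(\theta_n)$. Let $P_I=\det(E-H_I)$, where $H_I$ is the restriction to an integer interval $I$. With $P_{[a,a-1]}=1$ and $P_{[a,a-2]}=0$,
$$P_{[a,b]}=v_bP_{[a,b-1]}-h^2P_{[a,b-2]}.$$

**(P1)** $|P_I|\le1$ and $|\partial P_I/\partial v_n|\le1$.

**(P2)** If $|v_n|\ge2h$ on $I$, then $|P_I|\ge\prod_{n\in I}(|v_n|/2)$.

**(P3)** If $a<a'\le b+1$ and $b<b'$, then
$$P_{[a,b']}P_{[a',b]}-P_{[a,b]}P_{[a',b']}=-h^{2(b-a'+2)}P_{[a,a'-2]}P_{[b+2,b']}.$$

**(P4)** If $H\psi=E\psi$ on $[a,b]\ni n$, then
$$|P_{[a,b]}\psi(n)|\le h^{n-a+1}|\psi(a-1)|+h^{b-n+1}|\psi(b+1)|.$$

The first bound in (P1) follows by induction, and the derivative is a product of two determinants. For (P2), the ratio of successive determinants has modulus at least $|v_n|-h\ge h$, by induction. In (P3), both sides satisfy the recurrence in $b'$, vanish at $b'=b$, and agree at $b'=b+1$ by the Wronskian identity. Finally, (P4) is Cramer's rule combined with (P1).

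### Superharmonic functions

A *disc* will mean an open disc $\mathbb D=D(a,r)\subset\mathbb C$ with real centre. Its two *test segments* are the real segment $[a-r/4,a+r/4]$ and the upper segment obtained by adding $\mathrm ir/4$.

**Lemma 1.** *There are absolute constants $K\ge4$ and $\varepsilon_0\in(0,1)$ with the following property. Let $W\ge0$ be superharmonic on $D(a,r)$, with $W(z_0)\le\varepsilon_0$ for some $z_0\in D(a,r/2)$. Then there are a subdisc $\mathbb D'$ of radius $r/K$ and a superharmonic $W'\ge0$ on $\mathbb D'$ such that:*

- *$W'\ge1$ at every point of $\mathbb D'$ where $W\ge1$;*
- *the mean of $W'$ on each test segment of $\mathbb D'$ is at most $\varepsilon_0/4$.*

Call a nonnegative superharmonic function with the second property *light*. The lemma can be applied again to any light function.

*Proof.* Rescale to the unit disc. The Riesz decomposition gives $W=u+\int G(\cdot,\zeta)\,d\mu(\zeta)$, with $u\ge0$ harmonic, $\mu\ge0$, and
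$$G(z,\zeta)=\log\left|\frac{1-\bar\zeta z}{z-\zeta}\right|.$$
Since $G(z_0,\zeta)\ge c(1-|\zeta|)$, we have $\int(1-|\zeta|)\,d\mu\le C\varepsilon_0$. By Harnack's inequality, $u\le C\varepsilon_0$ on $D(0,1/2)$.

Let $K$ be a multiple of $4$. Among $K/4$ disjoint discs of radius $2/K$ in $D(0,1/2)$, choose one, $D(a',2/K)$, of mass at most $C\varepsilon_0/K$. Let $\mu'$ be the restriction of $\mu$ to it. On $\mathbb D'=D(a',1/K)$ put
$$W'(z)=2\int\log\frac{3/K}{|z-\zeta|}\,d\mu'(\zeta)\ge0.$$
The mean of the kernel on a test segment is at most $1+\log12$. So $W'$ is light once $K$ is a large absolute constant.

Let $z\in\mathbb D'$. If $\zeta\notin D(a',2/K)$, then $G(z,\zeta)\le K^2(1-|\zeta|)$. Otherwise $G(z,\zeta)\le\log\frac{3/K}{|z-\zeta|}+\log K$. Hence $W\le W'/2+C_K\varepsilon_0$ on $\mathbb D'$. Choose $\varepsilon_0<1$ with $C_K\varepsilon_0\le1/2$. ∎

## 3. A continuation principle

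Fix an integer $k\ge1$ and $\kappa\in(0,1]$. Let $m$ be the least integer with $2^m\ge K^{1+1/\kappa}$, and put $\varepsilon=\varepsilon_0/(40k^2m)$.

The data are:

- a real sequence $\theta$, a real energy $E$, and a number $0<\eta\le\rho/2$;
- an even integer $N_0\ge4$, with $N_j=2^jN_0$;
- a disc $X$ of radius $r_0\le\eta/N_m$, and a disc $Y$ of radius at most $\eta$.

All determinants in this section use the phases $\theta_n+nx+y$. Writing $N=N_j$, set
$$D_j=P_{[-N,N]},\qquad A_j=P_{[N/2,N]}P_{[-N,-N/2]},$$
$$B_j=P_{[N/2,2N]}P_{[-2N,-N/2]},\qquad Q_j=A_jB_j.$$
The four intervals in $Q_j$ have total length at most $5N_j$.

Let $X_j=\{x\in X:N_j|\operatorname{Im}x|<\eta\}$. On $X_{j+1}\times\overline Y$, (P1) and two applications of (P3) give
$$|\partial_yQ_j|\le N_j,\qquad |D_{j+1}A_j-D_jB_j|\le2h^{N_j}.\tag{1}$$

A disc $\mathbb D\subset X$ of radius $r$ is *$j$-admissible* if $N_{j+m}r\le\eta$ and at least one of the following holds:
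$$\text{(I)}\quad N_{j+m}r\ge\eta/K;\qquad\qquad\text{(II)}\quad r\ge r_0^{1+\kappa}\ \text{ and }\ N_jr\ge N_0r_0.$$

**Proposition 2.** *Let $h$ be small, depending only on $k$. Assume the following.*

**(S)** *For $x\in X$, the function $D_0(x,\cdot)$ has exactly $k$ zeros in $Y$, counted with multiplicity, and $|D_0|\ge h^{N_0/4}$ on $\partial Y$. For real $x\in X$, it takes both values $\pm h^{N_0/4}$ on $\overline Y\cap\mathbb R$.*

**(T)** *For every $j$, every $j$-admissible disc has a test segment with a subset of at least half its length on which*
$$|Q_i(x,y)|\ge h^{\varepsilon N_i}\qquad(j\le i<j+m,\ y\in Y).$$
*If $k=1$ and the segment is the real one, this is required only for real $y$.*

*Then, for some real $x,y$, there is an exponentially decaying eigenfunction with eigenvalue $E$.*

*Proof.* **Step 1: following the zeros.** Put
$$\tau_j=h^{N_j/4},\qquad\delta_j=h^{N_j/(20k)},\qquad F_j=D_j\prod_{i<j}\frac{A_i}{B_i}.$$
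We construct open sets $\Omega_j\subset X_j$ and, for $x\in\Omega_j$, sets $U_j=U_j(x)\subset Y$. The set $\{(x,y):x\in\Omega_j,\ y\in U_j(x)\}$ will be open, and the following will hold.

- **(a)** $|Q_i|\ge\delta_i/2$ on $\overline{U_j}$ for all $i<j$.
- **(b)** $F_j$ has exactly $k$ zeros in $U_j$, and $|F_j|\ge\tau_j/2$ on $\partial U_j$.
- **(c)** For real $x$, the function $F_j$ takes both values $\pm\tau_j/2$ on some real interval contained in $\overline{U_j}$.

By (S), we can start with $\Omega_0=X$ and $U_0=Y$. Given stage $j$, let $\xi_1,\dots,\xi_k$ be the zeros in (b). For $x\in\Omega_j\cap X_{j+1}$ put
$$R_j(x)=\prod_{l=1}^kQ_j(x,\xi_l).$$
This function is holomorphic. Indeed, locally in $x$, Rouché's theorem places all $k$ zeros inside fixed small circles, so the power sums of the numbers $Q_j(x,\xi_l)$ are contour integrals. Also $|R_j|\le1$. Define
$$\Omega_{j+1}=\{x\in\Omega_j\cap X_{j+1}:|R_j(x)|>\delta_j\},\qquad U_{j+1}=\{y\in U_j:|F_j|<\tau_{j+1}\}.$$

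Let $x\in\Omega_{j+1}$. Since $\tau_{j+1}=\tau_j^2<\tau_j/2$, we have $\overline{U_{j+1}}\subset U_j$, and $|F_j|=\tau_{j+1}$ on $\partial U_{j+1}$. As $\operatorname{diam}Y\le1$, the maximum principle for $\prod_l(y-\xi_l)/F_j$ gives
$$|F_j|\ge\tfrac12\tau_j\prod_l|y-\xi_l|\quad\text{on }U_j.$$
So every point of $\overline{U_{j+1}}$ lies within $(2\tau_j)^{1/k}$ of some $\xi_l$. Each $|Q_j(x,\xi_l)|$ exceeds $\delta_j$. Therefore (1) gives, on $\overline{U_{j+1}}$,
$$|Q_j|\ge\delta_j-2N_jh^{N_j/(4k)}\ge\delta_j/2.$$
This proves (a). On the same set, (1) also gives
$$|F_{j+1}-F_j|\le2h^{N_j}\prod_{i\le j}\frac2{\delta_i}\le2^{j+2}h^{9N_j/10}\le\frac{\tau_{j+1}}2.$$
Now (b) follows from Rouché's theorem. For (c), take a subinterval on which $F_j$ runs between $-\tau_{j+1}$ and $\tau_{j+1}$, with $|F_j|<\tau_{j+1}$ in its interior, and use the last estimate.

**Step 2: every $\Omega_j$ contains a real point.** For $j=0,m,2m,\dots$ we construct a $j$-admissible disc $\mathbb D$ and a light function $W_j$ on it, with $W_j\ge1$ on $\mathbb D\setminus\Omega_j$. This suffices, because a light function is less than $1$ at some real point.

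Start with $\mathbb D=X$ and $W_0=0$. Given stage $j$, note that $\mathbb D\subset X_{j+m}$. For $i=j,\dots,j+m-1$ define
$$W_{i+1}=\begin{cases}\min\left(1,\ W_i+\dfrac{\log|R_i|}{\log\delta_i}\right)&\text{on }\mathbb D\cap\Omega_i,\\[2mm]1&\text{on }\mathbb D\setminus\Omega_i.\end{cases}$$
This function equals $1$ off $\Omega_{i+1}$, is superharmonic on $\mathbb D\cap\Omega_i$, and satisfies $\min(1,W_i)\le W_{i+1}\le1$.

At a point outside $\Omega_i$ we have $W_i\ge1$. There the lower bound gives lower semicontinuity of $W_{i+1}$, and the upper bound gives the super-mean inequality. Thus $W_{i+1}$ is superharmonic on all of $\mathbb D$.

Since $W_j$ is light, the set in (T) contains a point $z$ with $W_j(z)\le\varepsilon_0/2$. As long as $W_i(z)<1$, we have $z\in\Omega_i$, and (T) gives
$$W_{i+1}(z)\le W_i(z)+20k^2\varepsilon=W_i(z)+\frac{\varepsilon_0}{2m}.$$
In the real variant of (T), this uses that the single zero is real, by (c). Hence $W_{j+m}(z)\le\varepsilon_0$.

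Apply Lemma 1 once. Then apply it as many more times as are needed to make the radius at most $\eta/N_{j+2m}$. Replace $W_{j+m}$ by the resulting light function.

It remains to check admissibility. If an extra application was needed, (I) holds. Once (I) holds it persists, since $2^m\ge K$. So if (I) fails at stage $j=lm$, then $r=r_0K^{-l}$ and
$$1\ge N_jr=(2^m/K)^lN_0r_0\ge K^{l/\kappa}N_0r_0.$$
This gives both inequalities in (II).

**Step 3: the eigenfunction.** For $j\ge1$, choose a real $x_j\in\Omega_j$ and a real zero $y_j\in U_j$ of $F_j$. By (a), $D_j(x_j,y_j)=0$. Let $\psi_j$ be a corresponding eigenvector on $[-N_j,N_j]$, extended by zero, with $\|\psi_j\|_\infty=1$.

For $N_0\le n\le N_j$, choose $i<j$ with $3N_i/4\le n\le3N_i/2$. If $n>3N_{j-1}/2$, take $i=j-1$ instead, and note that $\psi_j(2N_i+1)=0$. Then (P4) on $[N_i/2,2N_i]$ and (a) give
$$|\psi_j(n)|\le4h^{N_i/4}/\delta_i\le4h^{|n|/10}.$$
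The same holds for $n\le-N_0$. A subsequence of $(x_j,y_j,\psi_j)$ therefore converges in $\mathbb R^2\times\ell^2$. Its limit gives a nonzero, exponentially decaying eigenfunction. ∎

## 4. Proof of Theorem A

By compactness, it suffices to treat all $E\in[\min f,\max f]$ near a fixed $E_0$ in this interval, with constants independent of $\theta$. We may assume $\theta_0=0$.

If $E_0$ is an interior value, let $y_0$ be a point where $f-E_0$ changes sign. Otherwise let $y_0$ be any real zero of $f-E_0$. Let $k$ be the order of this zero. Take $\kappa=1$ and $N_0=12$.

Choose $c_0>0$ such that $\{|f-E_0|<2c_0\}$ has measure less than $1/24$. For $n\neq0$, the map $x\mapsto nx$ preserves measure on $\mathbb T$. So there is $x_0$ with
$$|f(\theta_n+nx_0+y_0)-E_0|\ge2c_0\qquad(0<|n|\le12).$$
Choose $\eta\le\min(c_0,\rho/2)$ such that $f-E_0$ has no zeros in $0<|\operatorname{Im}z|\le\eta$ or in $0<|z-y_0|\le\eta$. Put
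$$X=D(x_0,\eta/N_m),\qquad\eta_1=\frac{\eta}{2^{m+4}K},\qquad Y=D(y_0,\eta_1).$$
Take $E$ close enough to $E_0$, and then $h$ small.

**Condition (T).** With this choice of $r_0$, every admissible disc satisfies (I). On its upper segment, for $N_j/2\le|n|\le N_{j+m}$ and $y\in Y$,
$$\eta_1\le|\operatorname{Im}(nx+y)|\le\eta.$$
Hence $|v_n|\ge c>0$, and (P2) gives $|Q_i|\ge(c/2)^{5N_i}\ge h^{\varepsilon N_i}$.

**Condition (S).** On $X\times\overline Y$ we have $|v_n|\ge c_0$ for $0<|n|\le12$. Expanding at site $0$ gives
$$D_0=P_{[-12,-1]}P_{[1,12]}\left(E-f(y)-\frac{h^2}{v_1}-\frac{h^2}{v_{-1}}+O(h^4)\right).$$
The prefactor is bounded away from zero by (P2). The bracket is bounded away from zero on $\partial Y$, and it has $k$ zeros in $Y$ by Rouché's theorem.

Let $x$ be real. If $E_0$ is an interior value, the bracket has opposite signs at $y_0\pm\eta_1$.

If $E_0=\max f$, the bracket is positive at those two points. At $y_0$ we have $E-f(y_0)\le0$ and $0<v_{\pm1}\le1/2$, so the bracket is at most $-h^2$ there. The case $E_0=\min f$ is symmetric.

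Since $h^{N_0/4}=h^3$, (S) holds in all cases. Proposition 2 now proves Theorem A. ∎

## 5. Proof of Theorem B

Let $E_+$ be the top of the spectrum. By Theorem A, it suffices to treat $E\in[\max f,E_+]$. The bottom edge follows by replacing $f$ with $-f$ and conjugating by $(-1)^n$.

After a translation and the normalization of Section 2, we may assume
$$\max f=f(0)=0,\qquad f(z)=-bz^2+O(z^3),\quad b>0.$$
Fix $\eta\le\rho/2$ such that $|f(z)|\ge c\operatorname{dist}(z,\mathbb Z)^2$ for $|\operatorname{Im}z|\le\eta$.

Throughout, $h$ is small, and constants do not depend on $h$, $\theta$ or $E$. We use Proposition 2 with $k=1$ and $\kappa=1/(2\nu)$. This fixes $m$ and $\varepsilon$.

### 5.1 Wells

Write $E=he$ and $E_+=he_+$. Let $\Delta_d$ be the adjacency matrix of the path on $d$ sites. Its top eigenvalue is $e_d=2\cos\frac\pi{d+1}$. For $t\in\mathbb C^d$, with the maximum norm, define
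$$\Phi^0(t,e)=\det\big(\operatorname{diag}(e+bt_n^2)-\Delta_d\big).$$
At $(0,e_d)$, the principal $(d-1)$-minors of this matrix are positive. Hence $\partial_e\Phi^0>0$ there, and the Hessian in $t$ is positive definite. Fix $\gamma\in(0,1/4]$ such that these three properties hold for all real $t,e$ with $|t|,|e-e_d|\le\gamma$.

A *well* of $\theta\in\Theta$ is a block $n+[1,d]$ on which $\|\theta_j\|\le\gamma\sqrt h$. We call $n$ its index. Put
$$\pi_I=\prod_{n\in I}\big(h+\|\theta_n\|^2\big).$$

**Lemma 3.** *Distinct wells are disjoint, and $e_d\le e_+\le e_d+Ch$. There is $\sigma_1\in(0,\gamma]$ such that $P_I\ge c^{|I|}\pi_I$ whenever $I$ contains no well and $e\ge e_d-\sigma_1$.*

*Proof.* Call a site *high* if $\|\theta_n\|<2^{-d}\|\beta\|$, and *low* otherwise. Since the $d$-th difference is $\beta$, a run of high sites has length at most $d$. In particular, wells are disjoint.

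Write $V_n=f(\theta_n)$. At a low site $V_n\le-c$, so for a neighbour $n'$,
$$2h|\psi(n)\psi(n')|\le\tfrac14|V_n||\psi(n)|^2+Ch^2|\psi(n')|^2.$$
Thus $H_I-V/2$ is at most $Ch^2$ plus the direct sum of its restrictions to the maximal high runs in $I$, extended by zero on the low sites.

Each such restriction is at most $he_d$. If the run is not a well, then it is shorter than $d$ or contains a site with $V_n\le-c\gamma^2h$. In either case its restriction is at most $h(e_d-3\sigma_1)$, for a small $\sigma_1>0$.

This proves $e_+\le e_d+Ch$. If $I$ contains no well, it also gives $E-H_I\ge\sigma_1h-V/2$, and hence the determinant bound.

Finally, $\theta^0_n=\alpha(n-1)\cdots(n-d)$ belongs to $\Theta$ and vanishes on $[1,d]$. So $e_+\ge e_d$. ∎

For $t\in\mathbb C^d$, let $\theta(t)$ be $\theta^0$ plus the polynomial of degree less than $d$ that takes the value $\sqrt h\,t_n$ at $n=1,\dots,d$. The elements of $\Theta$ with a well at $[1,d]$ are exactly the $\theta(t)$ with $t$ real and $|t|\le\gamma$. We call $[1-i,0]$ and $[d+1,d+i]$ the *flanks* of length $i$.

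For every $\mu\in(0,1)$ there is an integer $L(\mu)$ such that, for any fixed $c>0$ and small $h$,
$$c^{|I|}\pi_I\ge h^{\mu|I|}\qquad(\theta\in\Theta,\ |I|\ge L(\mu)).\tag{2}$$
Indeed, by unique ergodicity, at most $\mu|I|/2$ sites of a long interval have $\|\theta_n\|\le\mu/8$.

If $[1,d]$ is a well, then (2) holds for flanks of *every* length. For the finitely many short lengths, this follows from $\|\theta_n^0\|>0$ for $n\notin[1,d]$.

Fix
$$M\ge\max\big(2L(\varepsilon/10),\,8/\varepsilon,\,20d\big),\qquad\lambda=\frac1{100M}.$$

**Lemma 4.** *There is $C_0$ with the following property. Let $\theta\in\Theta$, $0\le E\le2h$ and $N_0\ge M$, and let $Y$ have radius at most $\sqrt h$. Then the requirement in (T) holds for every $j$-admissible disc with $N_jr\ge C_0\sqrt h$.*

*Proof.* On the upper segment, the relevant phases $z_n$ satisfy
$$(C_0/8-1)\sqrt h\le|\operatorname{Im}z_n|\le\eta.$$
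For large $C_0$ this gives $|v_n|\ge2h+c\|\operatorname{Re}z_n\|^2$. The real parts form an element of $\Theta$. So (P2) and (2), with $\mu=\varepsilon/10$, give $|Q_i|\ge h^{\varepsilon N_i/2}$. ∎

### 5.2 Energies away from the edge

Let $\sigma_0>0$ be the small constant fixed in Section 5.4. Suppose $0\le e\le e_d-\sigma_0/2$. We use $\theta=\theta^0$, so the phases are $\theta(t)$ with $t_n=(y+nx)/\sqrt h$.

The function $w\mapsto\Phi^0((w,\dots,w),e)$ has a simple real zero at $w_e=\sqrt{(e_d-e)/b}$. By compactness in $e$, there are $c',c''\in(0,1]$ such that, for
$$Y=D(\sqrt h\,w_e,\,c'\sqrt h),\qquad X=D(0,\,c''\sqrt h),$$
the following holds for all $x\in X$. The function $y\mapsto\Phi^0(t,e)$ has exactly one zero in $Y$ and is uniformly bounded away from zero on $\partial Y$. For real $x$, it has opposite signs at the two real boundary points.

Fix an even $N_0\ge\max(M,C_0/c'')$. As $h\to0$, uniformly for bounded $(t,e)$,
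$$h^{-d}D_0\longrightarrow\Phi^0(t,e)\prod_{|n|\le N_0,\ n\notin[1,d]}\big(-f(\theta^0_n)\big).$$
The product is positive and $N_0/4>d$, so (S) holds. Every admissible disc has $N_jr\ge C_0\sqrt h$, so Lemma 4 gives (T). Proposition 2 therefore applies to these energies.

### 5.3 A determinant inequality at the edge

**An extremal configuration.** For $E>E_+$, the Neumann series in $(H+1)/(E+1)$ shows that $(E-H)^{-1}$ has a nonnegative, exponentially decaying kernel. So $\phi=(E-H)^{-1}\mathbf 1$ is bounded and nonnegative. Schur's test gives $\sup\phi\ge(E-E_+)^{-1}$.

Divide $\phi$ by its supremum, translate, and let $E\downarrow E_+$. By compactness, we obtain an element of $\Theta$ and a solution of $H\psi=E_+\psi$ with $0\le\psi\le1=\psi(0)$.

Put $L=L(1/4)$. Then $[-L,L]$ contains a well. Otherwise Lemma 3, (2) and (P4) would give $h^{(2L+1)/4}\le2h^{L+1}$.

The eigenvalue equation also gives $\psi(n)\ge h\psi(n\pm1)$. Translating the well to $[1,d]$, we obtain $\theta^*=\theta(t^*)$ with $|t^*|\le\gamma$ and
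$$H_{\theta^*}\psi=E_+\psi,\qquad0\le\psi\le1,\qquad\psi(1)\ge h^L.\tag{3}$$

**Separation of wells.** For $\theta\in\Theta$ put
$$u_n=h^{-1/2}\max_{1\le i\le d}\|\theta_{n+i}-\theta_i^*\|.$$
If $n$ is the index of a well, then $u_n\le1/2$. Taking $(d-1)$-th differences gives
$$\|(n-n')\beta\|\le2^{d-1}\sqrt h\,(u_n+u_{n'})\le\max(u_n,u_{n'}).\tag{4}$$

We also need
$$\prod_{j=1}^n\|j\beta\|\ge c^n.\tag{5}$$
This follows from an argument of Hardy and Littlewood. With $\omega=\exp(2\pi\mathrm i\beta)$, the function
$$g(z)=\exp\sum_{j\ge1}\frac{z^j}{j(1-\omega^j)}$$
is holomorphic in the unit disc, by the Diophantine condition. It satisfies $g(\omega z)=(1-z)g(z)$. Hence its $n$-th Taylor coefficient is $\prod_{j\le n}(1-\omega^j)^{-1}$, and Cauchy's estimate gives (5).

**Reduction to the well.** Let $P_i^\pm(t,e)$ be the determinants of the right and left flanks of length $i$, for the phases $\theta(t)$. When these are nonzero, the Schur complement formula and (P3) give
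$$P_{[1-\ell_-,\,d+\ell_+]}=h^dP^-_{\ell_-}P^+_{\ell_+}\Phi_{\ell_-,\ell_+},\tag{6}$$
where
$$\Phi_{\ell_-,\ell_+}=\det\Big(\operatorname{diag}\big(e-h^{-1}f(\sqrt h\,t_n)\big)-\Delta_d-g^-_{\ell_-}\Pi_1-g^+_{\ell_+}\Pi_d\Big),$$
$$g_\ell^\pm=\sum_{i=1}^\ell\frac{h^{2i-1}}{P_{i-1}^\pm P_i^\pm}.\tag{7}$$
Here $\Pi_1$ and $\Pi_d$ are coordinate projections.

Call a flank of length $i$ *regular* at a real point $(t,e)$ if its determinant is at least $h^{\lambda i}$. Let $\mathcal P_i$ be the closed complex polydisc with centre $(t^*,e_+)$ and radius $\min(1,h^{2\lambda i-1/2})$. Let $\frac12\mathcal P_i$ be the concentric polydisc of half that radius. Put $\ell_0=4(L+d)$.

**Lemma 5.** *Suppose all flanks of length at most $\ell+\ell_0$ are regular at $(t^*,e_+)$. Let $\ell_\pm\le\ell$ and $\Phi=\Phi_{\ell_-,\ell_+}$. Then:*

1. *$\operatorname{Re}P_i^\pm\ge h^{\lambda i}/2$ on $\mathcal P_\ell$ for $i\le\ell$;*
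2. *$\|\Phi-\Phi^0\|_{C^2(\frac12\mathcal P_\ell)}\le C\sqrt h$;*
3. *$\Phi(t,e_+)\ge0$ at real points $(t,e_+)\in\mathcal P_\ell$;*
4. *$\Phi(t^*,e_+)\le Ch^{(1+\min\ell_\pm)/2}$.*

*Proof.* For $1\le i\le\ell$, (P1) shows that $P_i^\pm$ varies on $\mathcal P_i$ by at most $Ci^dh^{2\lambda i}\le h^{\lambda i}/2$. The polydiscs are nested, so part 1 follows.

By Cauchy's estimates, the $i$-th term of (7) has $C^2$ norm at most $Ch^{2i-1-6\lambda i}\le Ch^{i/2}$ on $\frac12\mathcal P_i$. Together with the Taylor expansion of $f$, this gives part 2.

Part 3 follows from (6) and part 1, because $H_I\le E_+$ for every element of $\Theta$.

For part 4, put $\ell'=\ell+\ell_0$. By (3), (P4) and (6),
$$\Phi_{\ell',\ell'}(t^*,e_+)\le2h^{\ell'-L-d-2\lambda\ell'}\le2h^{\ell'/2}.$$
By (7), replacing $(\ell',\ell')$ with $(\ell_-,\ell_+)$ changes this value by at most $Ch^{(1+\min\ell_\pm)/2}$. ∎

**Lemma 6.** *There are $c_1>0$ and $C_1\ge1$ with the following property. Let $\theta\in\Theta$ and $e=e_+-\sigma$, where $0\le\sigma\le\sigma_1$. If every well in the finite interval $I$ has $u_n^2>C_1\sigma$, then*
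$$P_I\ge c_1^{|I|}\,\pi_I\prod_{\text{wells in }I}u_n^2.\tag{8}$$

*Proof.* Let $G\ge0$ be the least integer such that all wells in $I$ have $u_n\ge2^{-G}$. We use induction on $G$, and for fixed $G$ on $|I|$, simultaneously for all $\theta$ and $\sigma$. Intervals without wells are covered by Lemma 3.

Otherwise, translate a well with the smallest $u_n$ to $[1,d]$. Then
$$\theta=\theta(t),\qquad I=[1-\ell_-,d+\ell_+],\qquad u:=u_0=|t-t^*|.$$
The induction hypothesis applies to all flanks contained in $I$, and $\pi_{[1,d]}\le(2h)^d$. By (6), it therefore suffices to show
$$\Phi_{\ell_-,\ell_+}(t,e)\ge c_2u^2\tag{9}$$
with $c_2>0$ independent of $c_1$. We then choose $c_1$ with $(2c_1)^d\le c_2$. In the argument below, $c_1$ affects only how small $h$ must be.

*Flanks of $\theta$.* By (4) and the minimality of $u$, each other well in $I$ has $u_n\ge\|n\beta\|$. A well in a flank of length $i$ has $0<|n|\le i$. So (8), (5) and the flank version of (2) show that all flanks contained in $I$ are regular at $(t,e)$.

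*Flanks of $\theta^*$.* Let $\ell\ge0$ be minimal with $h^{\ell/2+1/4}\le u^2$. Then
$$h^{(\ell+1)/2}\le h^{1/4}u^2,\qquad u\le h^{\ell/8}.\tag{10}$$
By (4), every well of $\theta^*$ in a flank of length at most $\ell+\ell_0$ satisfies
$$u_n(\theta^*)\ge ch^{-1/2}(\ell+\ell_0)^{-\nu}\ge2h^{\ell/8}\ge2u.$$
The induction hypothesis for smaller $G$ thus applies to these flanks, with $\sigma=0$. As in the previous paragraph, they are regular at $(t^*,e_+)$. Hence Lemma 5 applies with this $\ell$.

*Convexity.* By (10) and $\sigma\le u\le1/2$, both $(t,e_+)$ and $(t,e)$ lie in $\frac12\mathcal P_\ell$. On the segment from $t^*$ to $t$, the function $\Phi_{\ell,\ell}(\cdot,e_+)$ is nonnegative and uniformly strongly convex. Evaluating it at the midpoint gives
$$\Phi_{\ell,\ell}(t,e_+)+\Phi_{\ell,\ell}(t^*,e_+)\ge cu^2.$$
Parts 2 and 4 of Lemma 5 now give
$$\Phi_{\ell,\ell}(t,e)\ge cu^2-Ch^{(\ell+1)/2}-C\sigma.$$

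*The actual flanks.* At $(t,e)$ we have
$$0\le g^\pm_{\ell_\pm}\le g^\pm_\ell+Ch^{(\ell+1)/2}\le C\sqrt h.$$
If $\ell_\pm\le\ell$, this holds because the terms of (7) are positive. If $\ell_\pm>\ell$, it follows from the regularity of the flanks in $I$.

In this range the determinant defining $\Phi$ is Lipschitz in $g^\pm$. It is also decreasing in $g^\pm$, since its principal $(d-1)$-minors are positive. Using (10), we conclude that
$$\Phi_{\ell_-,\ell_+}(t,e)\ge\big(c-Ch^{1/4}-C/C_1\big)u^2.$$
For large $C_1$, this proves (9). ∎

Apply Lemma 6 to $\theta^*$ with $\sigma=0$. With (4), (5) and (2), it shows that *all* flanks are regular at $(t^*,e_+)$. So Lemma 5 holds for every $\ell$.

Moreover, (P4) at the midpoints of the flanks shows that the solution $\psi$ in (3) decays exponentially. This settles $E=E_+$.

### 5.4 Energies near the edge

Let $e=e_+-\sigma$ with $0<\sigma\le\sigma_0\le\sigma_1$, and put $s=h\sigma$. We apply Proposition 2 to $\theta^*$. The phases are then $\theta(t)$ with
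$$t_n=t_n^*+(y+nx)/\sqrt h.$$
Let $N_0$ be the least even integer with $h^{N_0}\le s^M$. Then
$$M\le N_0\le M\log(1/s)+2,\qquad h^{N_0+1}\ge s^{2M}.$$
In particular, $\mathcal P_{N_0+1}$ has radius at least $\sigma^{1/25}$.

**Condition (S).** Put $\Psi=\Phi_{N_0+1,\,N_0-d}$. By Lemma 5, $0\le\Psi(t^*,e_+)\le s^2$. The function $\Psi(\cdot,e_+)$ is nonnegative at real points near $t^*$ and has bounded Hessian. Taking a step of size $s$ against the gradient therefore gives $|\nabla_t\Psi(t^*,e_+)|\le Cs$.

Let $q$ be the quadratic form given by half the $t$-Hessian of $\Phi^0$ at $(t^*,e_+)$, and let $b_1=\partial_e\Phi^0(t^*,e_+)$. For complex $t$ with $|t-t^*|\le C\sqrt\sigma$, Taylor's formula and part 2 of Lemma 5 give
$$\Psi(t,e)=q(t-t^*)-b_1\sigma+O\big(\sigma(\sqrt\sigma+\sqrt h)\big).$$
Put $b_2=q(1,\dots,1)$. Both $b_1$ and $b_2$ lie in a fixed compact subset of $(0,\infty)$. For $|x|,|y|\le C\sqrt s$ we obtain
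$$h\Psi=b_2y^2-b_1s+O\big(|x|\sqrt s+s(\sqrt\sigma+\sqrt h)\big).$$

Set
$$y_1=\sqrt{b_1s/b_2},\qquad Y=D(y_1,y_1/2),\qquad r_0=c_3\sqrt s,\qquad X=D(0,r_0).$$
On $\partial Y$ we have $|b_2y^2-b_1s|\ge\frac34b_1s$. Fix $c_3$ and $\sigma_0$ so small that the error term is at most $b_1s/4$ and the radius of $Y$ is at most $\sqrt h$.

Then $\Psi$ has exactly one zero in $Y$. For real $x$, it has opposite signs at the two real boundary points. By (6) and part 1 of Lemma 5, the same is true of $D_0$, and on $\partial Y$,
$$|D_0|\ge ch^{d-1}s\,h^{2\lambda N_0}\ge ch^{(d/M+2\lambda)N_0}\ge h^{N_0/4}.$$
Also $N_mr_0\le\eta$ for small $h$, uniformly in $\sigma$. This proves (S).

**Condition (T).** Consider a $j$-admissible disc of radius $r$. By Lemma 4 we may assume $N_jr<C_0\sqrt h$. Then (I) fails, so
$$r\ge r_0^{1+\kappa}\ge cs^{1/2+1/(4\nu)}.\tag{11}$$

We use the real test segment. Call $x$ *bad* if, for some real $y\in Y$, there is a well inside $\pm[N_j/2,N_{j+m}]$ with $u_n^2\le C_1\sigma$. Since $u_0\le C\sqrt\sigma$ and $|y|\le C\sqrt s$, (4) and the definition of $u_n$ then give
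$$\|n\beta\|\le C\sqrt s,\qquad\|\theta^*_{n+1}+(n+1)x-\theta_1^*\|\le C\sqrt s.$$

The integers satisfying the first inequality include $0$ and are $cs^{-1/(2\nu)}$-separated. So at most $CN_js^{1/(2\nu)}$ of them lie in the relevant range.

For each such $n$, the quantity $(n+1)x$ varies by less than $1$ on the segment. The second inequality therefore confines $x$ to a set of measure at most $C\sqrt s/N_j$. By (11), all bad points lie in a set of measure at most
$$Cs^{1/2+1/(2\nu)}\le r/4.$$
This is at most half the length of the segment.

For the remaining $x$ and all real $y\in Y$, Lemma 6 applies to each of the four intervals $I$ in $Q_i$, for $j\le i<j+m$. If $I$ contains wells, let $n'$ be the index of one with the smallest $u_{n'}$. Then $u_{n'}^2\ge s$, and every other well has $u_n\ge\|(n-n')\beta\|$ by (4). So (8) and (5) give
$$P_I\ge s\,c^{|I|}\pi_I.$$
Using (2) with $\mu=\varepsilon/10$, we obtain
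$$|Q_i|\ge s^4h^{\varepsilon N_i/2}\ge h^{4N_0/M+\varepsilon N_i/2}\ge h^{\varepsilon N_i}.$$
This proves (T), and Proposition 2 applies.

### 5.5 Conclusion

By Lemma 3, $e_+-\sigma_0\le e_d-\sigma_0/2$ for small $h$. Sections 5.2–5.4 therefore cover all of $[0,E_+]$.

Together with the symmetric statement at the bottom and Theorem A, this shows that every $E\in[E_-,E_+]$ is an eigenvalue of $H_\theta$ for some $\theta\in\Theta$, with an exponentially decaying eigenfunction. The spectrum does not depend on $\theta\in\Theta$, so it equals $[E_-,E_+]$. Lemma 3 gives the asymptotics of the endpoints. ∎

## References

- [ABD] A. Avila, J. Bochi, D. Damanik, *Cantor spectrum for Schrödinger operators with potentials arising from generalized skew-shifts*, Duke Math. J. 146 (2009).
- [B] J. Bourgain, *Green's Function Estimates for Lattice Schrödinger Operators and Applications*, Ann. of Math. Studies 158 (2005).
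- [BGS] J. Bourgain, M. Goldstein, W. Schlag, *Anderson localization for Schrödinger operators on $\mathbb Z$ with potentials given by the skew-shift*, Comm. Math. Phys. 220 (2001).
- [F] H. Furstenberg, *Strict ergodicity and transformation of the torus*, Amer. J. Math. 83 (1961).
- [GSV] M. Goldstein, W. Schlag, M. Voda, *On the spectrum of multi-frequency quasiperiodic Schrödinger operators with large coupling*, Invent. Math. 217 (2019).
- [K] H. Krüger, *The spectrum of skew-shift Schrödinger operators contains intervals*, J. Funct. Anal. 262 (2012); arXiv:1009.0913.
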